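\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\MSF}{\mathrm{MSF}}
\newcommand{\rt}{\mathit{rt}}
\newcommand{\hn}{\hat{n}}

\title{Distributed MST in $O(D+\sqrt{n})$ Time with $O(m+n\log n)$ Messages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the minimum spanning tree (MST) problem in the CONGEST model, on graphs with $n$ vertices, $m$ edges and hop-diameter $D$. Kutten and Peleg solved it in $O(D+\sqrt n\log^* n)$ time with $O(m+n^{3/2})$ messages. Elkin solved it in $O((D+\sqrt n)\log n)$ time with $O(m\log n+n\log n\log^* n)$ messages.

We give a Las Vegas algorithm that takes $O(D+\sqrt n)$ time and $O(m+n\log n)$ messages. It needs no leader, only a polynomial upper bound on $n$. In this setting all four terms are necessary. The terms $D$ and $m$ were known to be, and we prove lower bounds for $\sqrt n$ and $n\log n$.

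Given a root vertex, as in Elkin's algorithm, either bound can also be achieved deterministically. We obtain time $O(\sqrt n+D\log n)$ with $O(m+n\log n)$ messages, and time $O(D+\sqrt n)$ with $O(m+n\log^{O(1)}n)$ messages. Both bounds therefore hold deterministically unless the graph has polylogarithmic average degree and diameter above $\sqrt n/\log n$.
\end{abstract}

\section{Introduction}

\subsection{Background and New Results}

Gallager, Humblet and Spira \cite{GHS83} showed that a network can compute its MST with $O(m+n\log n)$ messages. Later work \cite{G85,A87} brought the running time down to $O(n)$ at the same message cost. Sublinear time was reached in \cite{GKP98,KP98}, where the algorithm of Kutten and Peleg takes $O(D+\sqrt n\log^* n)$ rounds and $O(m+n^{3/2})$ messages. Rebalancing its two stages lowers the factor $\log^* n$ to $\sqrt{\log^* n}$, but does not remove it. The best lower bound on time that we know of is $\Omega(D+\sqrt{n/\log n})$ \cite{PR00,E06,DHK12}.

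Peleg and Rubinovich \cite{PR00} asked whether the message complexity of a fast algorithm can be reduced towards $O(m+n\log n)$. Pandurangan, Robinson and Scquizzato \cite{PRS17} achieved $\tO(D+\sqrt n)$ time and $\tO(m)$ messages with randomization.\footnote{$\tO$ hides factors polylogarithmic in $n$.} Elkin \cite{E20} gave a deterministic algorithm with time $O((D+\sqrt n)\log n)$ and $O(m\log n+n\log n\log^* n)$ messages. A recent paper \cite{EG26} lists these bounds as the state of the art.

We remove the extra factors. Our main result is a Las Vegas algorithm with
\[
O(D+\sqrt n)\ \text{time}\qquad\text{and}\qquad O(m+n\log n)\ \text{messages},
\]
in expectation and with high probability (Theorem~\ref{thm:main}). The algorithm of \cite{E20} starts from a root vertex. Ours can elect one within the same bounds, provided that the vertices know a polynomial upper bound on $n$.

Both bounds are tight. Every deterministic or Las Vegas algorithm needs $\Omega(\sqrt n)$ time on graphs of diameter $n^\epsilon$, for any fixed $\epsilon>0$ (Theorem~\ref{thm:lbtime}). Without a root, every randomized algorithm that takes $O(n)$ time on rings of unknown size needs $\Omega(n\log n)$ messages (Theorem~\ref{thm:lbmsg}). The bound $\Omega(D)$ on time is folklore, and the bound $\Omega(m)$ on messages is due to \cite{AGPV90,KPP15}.

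Given a root, we also obtain two deterministic algorithms.
\begin{itemize}
\item The first takes $O(\sqrt n+D\log n)$ time and $O(m+n\log n)$ messages (Theorem~\ref{thm:basic}). It improves both bounds of \cite{E20}.
\item The second takes $O(D+\sqrt n)$ time and $O(m+n\log^{O(1)}n)$ messages (Theorem~\ref{thm:det}). It improves both bounds of \cite{KP98}. With Theorem~\ref{thm:lbtime}, it shows that the deterministic time complexity of MST is $\Theta(D+\sqrt n)$.
\end{itemize}
Without a root, one can precede the first algorithm by the deterministic election of \cite{KPP15}, which takes $O(D\log n)$ time and $O(m\log n)$ messages. The result is still better than \cite{E20}.

We fall short of a deterministic algorithm with both optimal bounds on \emph{all} graphs. We obtain one when $D\le\sqrt n/\log n$, and when $m\ge n\log^c n$ for a suitable constant $c$. The remaining case is open. We also do not know whether the term $n\log n$ is necessary when a root is given.

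\subsection{Technical Overview}

As in \cite{KP98,PRS17,E20}, we first build a forest of $O(n/k)$ MST fragments of diameter $O(k)$, where $k\approx\max\{D,\sqrt n\}$. We then merge the fragments with the help of a BFS tree.

The factor $\log^* n$ in the first stage comes from local symmetry breaking. To avoid it, we let fragments grow with no control on their diameters, and then cut them along their Euler tours. The cut points are chosen by the winnowing rule of \cite{SWA03}, which works well under a random order of the names. A polylogarithmic family of orders always contains a good one, and the network finds it with a constant number of convergecasts.

The second stage of \cite{E20} runs $O(\log n)$ Boruvka phases, each of which pays for the diameter of a fragment. We cut the fragments again into shorter pieces, and aggregate the pieces' reports inside the BFS tree. Then only the term $D$ is multiplied by $\log n$.

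To remove this last factor, we delete non-MST edges inside clusters of diameter $k/\log^{O(1)}n$, where many phases are affordable. Only $\tO(n/k)$ edges between fragments survive, and sending them to the root costs $\tO(n)$ messages. The deterministic algorithm stops here. The Las Vegas algorithm filters the survivors once more, using the sampling lemma of Karger, Klein and Tarjan \cite{KKT95}.

To elect a root, we first thin the graph to $O(n)$ edges while keeping its diameter $O(D+\sqrt n)$. This uses the clustering of Miller, Peng and Xu \cite{MPX13}, with heavy-tailed shifts in place of exponential ones.

\subsection{Related Work}

Haeupler, Hershkowitz and Wajc \cite{HHW18} extended simultaneous near-optimality to other problems. Elkin and Goldenfeld \cite{EG26} obtained it with polylogarithmic memory. All of this concerns the clean network model. If vertices initially know their neighbors' identities, then $o(m)$ messages can suffice; see \cite{IKM26} and its references.

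Several of our tools are borrowed. Merging along many lightest edges per phase is due to Lotker et al.\ \cite{LPPP05}. Fischer, Horowitz and Oshman \cite{FHO22} combined such phases with the sampling of \cite{KKT95} and the labels of \cite{KKKP04} in a massively parallel model, and the last step of our Las Vegas algorithm follows their plan. Our deterministic clustering is a variant of that of Rozho\v{n} and Ghaffari \cite{RG20}, which was used for message-efficient algorithms in \cite{GT23}.

Our time lower bound uses the highway graphs and simulation argument of \cite{PR00,DHK12}. A reduction from equality testing was used for MST verification in \cite{KKP13}. An $\Omega(n\log n)$ message bound for synchronous rings was proved in \cite{FL87} for deterministic algorithms that are comparison-based or have a very large identity space. Ours applies to randomized algorithms with polynomially bounded identities.

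\section{Preliminaries}

The network is a connected simple graph $G=(V,E)$. Identities and weights have $O(\log n)$ bits. In each synchronous round, a vertex may send $O(1)$ \emph{words} over each incident edge, where a word is an identity, a weight or an $O(\log n)$-bit number. Local computation is free. Initially a vertex knows its identity and the weights of its edges. At the end it must know which of its edges are in the MST. Ties between weights are broken by the identities of the endpoints, so the MST is unique.

A \emph{Las Vegas} algorithm never gives a wrong output. \emph{With high probability} (whp) means with probability at least $1-n^{-c}$, for any prescribed constant $c$. Logarithms are binary. We assume that $n$ exceeds a suitable constant, since a smaller graph can be collected at one vertex.

Until Section~\ref{sec:elect} there is a designated root $\rt$. In $O(D)$ rounds and $O(m)$ messages it builds a BFS tree $\tau$, whose height $h$ satisfies $h\le D\le 2h$. Within the same bounds every vertex learns $n$, $h$, its depth, and a \emph{name} in $\{0,\dots,n-1\}$ (its preorder number), and sends its identity and name to its neighbors. Throughout, we write
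\[
k=\text{the largest power of 2 not exceeding }\max\{h,\sqrt n\},\qquad r=\lceil\max\{h,\sqrt n/\log n\}\rceil .
\]
Thus $k=\Theta(D+\sqrt n)$, $n/k=O(\sqrt n)$ and $h\le r=O(k)$. Each step below is allotted a number of rounds that all its participants know.

A \emph{fragment} is a subtree of the MST. An \emph{MST forest} $\cF$ is a partition of $V$ into fragments. The multigraph $G/\cF$ is obtained by contracting the fragments and dropping loops. The MST of $G$ consists of the edges of $\cF$ and the MST of $G/\cF$. For a set $A$ of edges of $G/\cF$, let $\MSF(A)$ be its minimum spanning forest in $G/\cF$. No edge of $A\setminus\MSF(A)$ is in the MST, and the lightest edge leaving any vertex set is in the MST.

We use the pipelining technique of \cite{GKP98,KP98} in the following form.

\begin{lemma}\label{lem:pipe}
Let $U$ items be stored at the vertices of a rooted tree of height at most $t$. The vertices know their depths, $t$ and $N$. Each of the following takes $O(t+N)$ rounds and $O(tU)$ messages.
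\begin{enumerate}
\item[(a)] The items are edges of a multigraph on at most $N$ nodes. The root learns their minimum spanning forest, and then sends one word about each forest edge to the vertices storing it.
\item[(b)] The items are key-value pairs with at most $N$ distinct keys. The root learns the least value of each key, and then sends one word per key to the vertices storing that key.
\end{enumerate}
In (a), the root can learn the $g$ lightest forest edges in $O(t+g)$ rounds, with at most $g$ messages per tree edge.
\end{lemma}

\begin{proof}
For (a), let $M_v$ be the minimum spanning forest of the edges stored in the subtree of $v$. If $v$ has depth $i$, it sends the $j$th lightest edge of $M_v$ to its parent in round $t-i+j$. We check that it can do so. An edge $e\in M_v$ that is stored in the subtree of a child $u$ also belongs to $M_u$. Its position in $M_u$ is at most its position in $M_v$, since the position is the graphic-matroid rank of the stored edges no heavier than $e$. By induction, $v$ has received the first $j$ edges of $M_v$ in time. Kruskal's algorithm, applied to all edges that $v$ knows, outputs these $j$ edges first. Stopping at $j=g$ gives the last assertion.

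For (b), $v$ sends in round $t-i+j$ the $j$th smallest key of its subtree, with its least value. In both cases each item travels over at most $t$ edges. The answers are delivered by running the schedule backwards.
\end{proof}

\section{The Basic Algorithm and its Analysis}\label{sec:basic}

Section~\ref{sec:forest} shows how to compute, in $O(k)$ rounds and $O(m+n\log n)$ messages, a \emph{base forest} with $O(n/k)$ fragments. It also partitions these fragments into $O(n/r)$ rooted subtrees of height $O(r)$, called \emph{pieces}. The pieces stay fixed while fragments merge.

Fix an integer $g$ with $2\le g\le\sqrt n$. Let $\cF$ be the current MST forest, and let $N=|\cF|\ge2$. Every vertex knows $N$ and the name of its fragment. For a set $X$ of vertices of one fragment, take the lightest edge from $X$ to each other fragment adjacent to $X$. The \emph{list} of $X$ consists of the $g$ lightest of these edges, or of all of them if there are fewer. A \emph{$g$-phase} has four steps.

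\paragraph{Step 1: lists of vertices.}
A vertex $v$ tests its undiscarded edges in increasing order of weight, in batches of sizes $g,2g,4g,\dots$. A test asks the neighbor for its fragment's name. The vertex permanently discards a tested edge if it leads to its own fragment, or to a fragment to which $v$ has found a lighter edge. It stops once it has retained at least $g$ edges in this phase, or has no edges left to test.

Fragments only merge, so a discarded edge never belongs to a later list of $v$. Hence $v$ finds its list. Fewer than $g$ edges are retained before the last batch, and that batch is at most $g$ larger than all earlier batches together. The step therefore takes $O(\log n)$ rounds and $O(gn)$ messages, plus $O(1)$ messages per discard.

\paragraph{Step 2: lists of pieces.}
The edges leaving a fragment from a piece form a star with parallel edges in $G/\cF$. The list of the piece consists of the $g$ lightest edges of the minimum spanning forest of this star, and each of them is in the list of its endpoint. By Lemma~\ref{lem:pipe}, the roots of the pieces learn their lists in $O(r+g)$ rounds and $O(gn)$ messages.

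\paragraph{Step 3: merging.}
Let $A$ be the union of the lists of the pieces. By Lemma~\ref{lem:pipe}(a), $\rt$ learns $\MSF(A)$ in $O(h+N)$ rounds and $O(h\cdot gn/r)=O(gn)$ messages. It puts each fragment in a group of its own. While there are at least two groups and some group has at most $g$ fragments, it chooses the lightest edge of $\MSF(A)$ leaving that group, and merges the two groups it joins. The final groups are the new fragments.

\begin{lemma}\label{lem:safe}
If $Z\neq V$ is a union of at most $g$ fragments, then the lightest edge $e$ of $G$ leaving $Z$ is in $\MSF(A)$.
\end{lemma}

\begin{proof}
Let $P\subseteq Z$ be the piece containing an endpoint of $e$. Every lighter edge from $P$ to another fragment ends in one of the at most $g-1$ other fragments of $Z$. So $e$ is in the list of $P$. Since $e$ is an MST edge, $e\in\MSF(A)$.
\end{proof}

Thus only MST edges are chosen. Either one fragment remains, or each new fragment contains more than $g$ old ones.

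\paragraph{Step 4: reporting.}
The root announces the new value of $N$ and reports the chosen edges to the pieces that listed them. It also delivers the new fragment names to the pieces by Lemma~\ref{lem:pipe}(b), with the old names as keys. Each piece broadcasts its new name and its chosen edges, whose endpoints notify each other. This takes $O(h+N+r+g)$ rounds and $O(gn)$ messages.

\medskip
A $g$-phase thus takes $O(N+r+g+\log n)$ rounds and $O(gn)$ messages, apart from discards. There are at most $2m$ discards in all, and $O(\log_g n)$ phases. The values of $N$ decrease geometrically, so they sum to $O(\sqrt n)$. Also, $(r+g+\log n)\log_g n=O(\sqrt n+D\log_g n)$ and $g\log_g n=\Omega(\log n)$. This proves our first result.

\begin{theorem}\label{thm:basic}
Given a root and an integer $2\le g\le\sqrt n$, the MST can be computed deterministically in $O(\sqrt n+D\log_g n)$ time with $O(m+ng\log_g n)$ messages. For $g=2$, the bounds are $O(\sqrt n+D\log n)$ and $O(m+n\log n)$.
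\end{theorem}

The algorithm only copies and compares weights and identities. It can therefore be run in a connected subgraph of $G$, with $n$, $m$ and $D$ replaced by the parameters of the subgraph.

\section{Constructing an MST Forest}\label{sec:forest}

We first grow large fragments and then cut them. The growing procedure is standard \cite{G85,A87,KP98}.

\begin{lemma}\label{lem:grow}
An MST forest of rooted fragments, each with at least $k$ vertices, can be computed deterministically in $O(k)$ rounds with $O(m+n\log n)$ messages.
\end{lemma}

\begin{proof}
Start with singletons and run phases $i=0,\dots,\log k-1$. Before phase $i$, every fragment has at least $2^i$ vertices. Each root counts the vertices of its fragment up to depth $2^{i+1}$. If there are fewer than $2^{i+1}$, it has counted the whole fragment. The fragment is then \emph{small}, and its root announces its name to all its vertices.

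Each vertex of a small fragment tests its undiscarded edges one at a time, lightest first. It permanently discards an edge whose other endpoint received the same announcement, and stops at the first edge that it does not discard. It makes at most $2^{i+1}$ tests. A convergecast finds the lightest edge leaving the fragment, which exists because $2^{i+1}\le n$. The fragment is re-rooted at its endpoint of this edge, and the other endpoint becomes the parent. If two fragments choose the same edge, the endpoint with the larger name stays a root. No other cycle can arise, since weights are distinct.

Every small fragment merges with another fragment, so the invariant is preserved. Phase $i$ takes $O(2^i)$ rounds and $O(n)$ messages, plus $O(1)$ per discard.
\end{proof}

The trees produced by Lemma~\ref{lem:grow} may be very deep. The next lemma cuts them without traversing them from end to end.

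\begin{lemma}\label{lem:cut}
Let $\log n\le\ell\le n$. A rooted spanning forest of $G$ with $O(n/\ell)$ trees can be cut deterministically into $O(n/\ell)$ rooted trees of height $O(\ell)$, in $O(\ell+h)$ rounds with $O(n\log n)$ messages. Every vertex learns its depth and the name of its new root.
\end{lemma}

\begin{proof}
Let $L=\lceil\log n\rceil$ and $s=\lceil\ell/L\rceil$, so $Ls=\Theta(\ell)$. View the Euler tour of each tree, starting at its root, as a path whose \emph{positions} are the directed edges of the tree. The position $(u,v)$ is hosted by $u$, and its $2L$-bit name consists of the names of $u$ and $v$. There are at most $2n$ positions. A round of communication along the tours takes $O(1)$ rounds in $G$.

\emph{Placing marks.} We use the ruling set procedure of \cite{AGLP89}. Initially every position is marked. For each of the $2L$ bits in turn, the marks whose bit is 0 run a joint BFS to distance $s-1$ along the tours. The marks it reaches whose bit is 1 are erased. In the end, distinct marks on a tour are at distance at least $s$, and every position is within distance $2Ls$ of a mark.

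Now mark the first position of every tour. Each mark sends a counter forward, as far as the next mark or the end of the tour, and every $s$th position that the counter visits is marked too. There are now $M=O(n/s)$ marks, and every position is less than $s$ steps after a mark. By $L$ relays between consecutive marks, each mark learns the names of the next $L$ marks on its tour. All this takes $O(Ls)$ rounds and $O(nL)$ messages.

\emph{Selecting marks.} Let $\pi$ be a linear order on the possible names of positions. Let $x_1,\dots,x_t$ be the marks of a tour. For $j\le t-L$, let $\mu_j$ be the $\pi$-least of $x_j,\dots,x_{j+L}$. Call $x_j$ \emph{selected} if $\mu_j\in\{x_j,x_{j+L}\}$.

Among any $L$ consecutive marks $x_a,\dots,x_{a+L-1}$ with $a+L-1\le t-L$, one is selected. Indeed, if $x_j$ and $x_{j+1}$ are both unselected, then $\mu_j=\mu_{j+1}$, as both are the least of $x_{j+1},\dots,x_{j+L}$. If none of the $L$ marks were selected, the common value $x_c$ of $\mu_a,\dots,\mu_{a+L-1}$ would satisfy $a+L-1<c<a+L$, which is impossible. So for every $\pi$, each position is within distance $O(Ls)$ of $x_1$ or of a selected mark.

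\emph{Choosing the order.} There is a family of $q=L^4$ orders with the following property: in every set of $L+1$ names, each member is least under at most $2q/(L+1)$ of the orders. For $q$ independent random orders, the Chernoff and union bounds show that the property fails with probability at most
\[
(L+1)\,2^{2L(L+1)}\,e^{-q/(3(L+1))}<1 .
\]
Every vertex computes the lexicographically first such family locally. On average over the family, at most $4M/(L+1)=O(n/\ell)$ marks are selected.

Index the family by $\{1,\dots,L\}^4$, and fix the four coordinates one at a time. For each value of the next coordinate, every vertex counts the pairs $(x,\pi)$ in which $x$ is a mark that it hosts, $\pi$ agrees with this value and with the coordinates already fixed, and $\pi$ selects $x$. The $L$ counts are summed over $\tau$ in a pipeline, and $\rt$ broadcasts the value with the least sum. This takes $O(h+L)$ rounds and $O(nL)$ messages. The average never increases, so the final order selects $O(n/\ell)$ marks.

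\emph{Cutting.} The \emph{centers} are the old roots and the hosts of the selected marks. There are $O(n/\ell)$ of them, and every vertex is within distance $O(\ell)$ of a center in its tree. A joint BFS from the centers, along the edges of the forest, produces the required trees.
\end{proof}

Apply Lemma~\ref{lem:grow}, then Lemma~\ref{lem:cut} with $\ell=k$ to obtain the base forest, and then Lemma~\ref{lem:cut} with $\ell=r$ to obtain the pieces. This gives what Section~\ref{sec:basic} needs.

\begin{theorem}\label{thm:forest}
Given a root, one can deterministically compute an MST forest with $O(n/k)$ fragments of diameter $O(k)$, and a partition of its fragments into $O(n/r)$ rooted subtrees of height $O(r)$, in $O(k)$ time with $O(m+n\log n)$ messages.
\end{theorem}

\section{A Deterministic Algorithm with Optimal Running Time}

We need a version of the clustering of \cite{RG20}. The original procedure handles names bit by bit. In part (i) below we use four large digits instead, so that each edge is scanned only $O(1)$ times.

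\begin{lemma}\label{lem:carve}
Let $H$ be a connected spanning subgraph of $G$, let $S\subseteq V$, and let $\sigma\ge1$. Give each vertex of $S$ an integer mass between $1$ and $n$. One can deterministically compute disjoint clusters in $S$ that contain at least $3/4$ of the mass and are at pairwise distance more than $\sigma$ in $H$. Each cluster is contained in a rooted tree of its own, which may also contain other vertices. The following bounds can be achieved.
\begin{enumerate}
\item[(i)] If $\sigma=1$, the trees have height $O(\log n)$ and each vertex is in $O(1)$ trees. The cost is $\tO(n^{1/4})$ rounds and $O(|E(H)|+n\log n)$ messages.
\item[(ii)] For any $\sigma$, the trees have height $\tO(\sigma)$ and each vertex is in $\tO(1)$ trees. The cost is $\tO(\sigma)$ rounds and $\tO(|E(H)|)$ messages.
\end{enumerate}
\end{lemma}

\begin{proof}
Write names with $d$ digits in base $B$. Take $d=4$ and $B=\lceil n^{1/4}\rceil$ for (i), and $d=\lceil\log n\rceil$ and $B=2$ for (ii). Initially each vertex of $S$ is alive and forms a cluster labeled by its name.

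For each digit $i=1,\dots,d$, we run \emph{turns} $x=0,\dots,B-1$. In turn $x$, the clusters whose $i$th digit is $x$ are \emph{active}. A turn consists of steps. The \emph{sources} of its first step are all vertices of active clusters. The sources of each later step are the vertices that joined an active cluster in the preceding step.

In a step, the sources run a joint BFS to depth $\sigma$ in $H$, and each vertex that is reached follows one of the first waves to arrive. A reached living vertex whose label has $i$th digit greater than $x$ \emph{proposes} to the cluster of that wave. Each active cluster $C$ computes its own mass and the mass of its proposers by a convergecast. If the latter exceeds $1/(4d)$ times the former, the proposers join $C$, and their BFS paths are added to its tree. Vertices already in the tree keep their parents. Otherwise the proposers die, and $C$ has no more sources in this turn.

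Each acceptance multiplies the mass of $C$ by more than $1+1/(4d)$. So after $O(d\log n)$ steps no sources remain, and the turn ends. For a fixed digit, each cluster kills proposers at most once, and it loses no vertices afterwards. Hence at most a $1/(4d)$ fraction of the mass dies per digit, and at most $1/4$ dies in all.

We claim that after digit $i$, living vertices whose labels differ in one of the first $i$ digits are at distance more than $\sigma$. By induction, a proposer agrees in the first $i-1$ digits with the cluster it joins, so these digits do not change. At the end of turn $x$, every vertex with $i$th digit $x$ has been a source. Thus no living vertex with a greater $i$th digit is within distance $\sigma$ of it. Later turns move vertices only between digits greater than $x$. This proves the claim, and hence the separation.

A tree grows in $O(d^2\log n)$ steps, each adding at most $\sigma$ to its height. In (i), a vertex is a source at most once per digit and joins at most one tree per digit. So the searches cost $O(|E(H)|)$ messages, the convergecasts cost $O(n\log n)$, and there are $O(n^{1/4}\log n)$ steps of $O(\log n)$ rounds each. In (ii), there are $O(\log^3n)$ steps, and a vertex joins at most one tree per step. Overlapping trees are served in rotation, so a step takes $\tO(\sigma)$ rounds and $\tO(|E(H)|)$ messages.
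\end{proof}

We now describe the algorithm. Let $c$ be a large constant. Compute the base forest and run one $g$-phase with $g=\lceil\log^c n\rceil$. Unless the MST is complete, the resulting forest $\cF$ has
\[
N=O\big(n/(k\log^c n)\big)=O(k/\log^c n)
\]
fragments. Neighbors exchange their fragment names. Initially all edges between distinct fragments are \emph{candidates}, and we delete a candidate only if it is not in the MST. Let $H$ consist of the edges of $\cF$ and the current candidates. It contains the MST, so it is connected.

\paragraph{Stage I: reducing to $O(n)$ edges.}
Repeat the following $\lceil2\log n\rceil$ times. Apply Lemma~\ref{lem:carve}(i) with $S=V$, taking degrees in $H$ as masses. The unclustered vertices have total degree at most $|E(H)|/2$, and distinct clusters are not adjacent. So at least half of the edges of $H$ lie inside clusters.

Each cluster $C$ computes $\MSF(A_C)$, where $A_C$ is the set of candidates inside $C$, and deletes the rest of $A_C$. It does so by $O(\log n)$ Boruvka phases, starting with one group per fragment that meets $C$. In a phase, each vertex finds its lightest edge of $A_C$ to another group, as in Step~1 of Section~\ref{sec:basic} with $g=1$. By Lemma~\ref{lem:pipe}(b), the root of the cluster's tree learns the lightest such edge of each group. It returns the chosen edges and the new group names. All the phases together take $O((N+\log n)\log n)$ rounds and $O(|A_C|+|C|\log^2n)$ messages.

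Since $|\MSF(A_C)|<|C|$, an iteration leaves at most $|E(H)|/2+2n$ edges in $H$. Therefore $|E(H)|=O(n)$ at the end, and the sizes of $H$ over all iterations sum to $O(m+n\log n)$. The stage takes $O(k)$ rounds and $O(m+n\log^3n)$ messages.

\paragraph{Stage II: reducing to $\tO(n/k)$ candidates.}
For $\ell=1,2,4,\dots$, as long as $\ell\le k/\log^c n$, do the following. Apply Lemma~\ref{lem:carve}(ii) with unit masses and $\sigma=2\ell$, taking $S$ to be the set of vertices not yet clustered for this $\ell$. After $O(\log n)$ applications every vertex is clustered. Store each candidate at its endpoint with the smaller name. Using Lemma~\ref{lem:pipe}(a), each cluster computes the $\MSF$ of the candidates stored in it, and deletes the others.

\begin{lemma}\label{lem:survive}
After the iteration for $\ell$, there are $O(n\log n/\ell)$ candidates.
\end{lemma}

\begin{proof}
Consider the clusters of one application of Lemma~\ref{lem:carve}. Their $\ell$-neighborhoods in $H$ are disjoint. Say that a cluster $C$ \emph{touches} a fragment $F$ if some candidate stored in $C$ has an endpoint in $F$. Then $C$ keeps at most as many candidates as it touches fragments.

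Suppose that $C$ touches $F$. Since $F$ is connected in $H$, at least $\min\{|F|,\ell\}$ of its vertices lie in the $\ell$-neighborhood of $C$. So there are at most $n/\ell$ touching pairs $(C,F)$ with $|F|\ge\ell$. A smaller fragment is touched by at most one cluster, so there are at most $N=O(n/\ell)$ other pairs. Sum over the $O(\log n)$ applications.
\end{proof}

The iteration for $\ell$ starts with $\tO(n/\ell)$ candidates, and its trees have height $\tO(\ell)$. It therefore takes $\tO(\ell+N)$ rounds and $\tO(n)$ messages. The hidden polylogarithmic factor in the number of rounds does not depend on $c$. So for large enough $c$, the whole stage takes $O(k)$ rounds.

Finally, apply Lemma~\ref{lem:pipe}(a) on $\tau$ to the remaining $\tO(n/k)$ candidates. This finds and reports the MST of $G/\cF$ in $O(k)$ rounds, with $\tO(hn/k)=\tO(n)$ messages.

\begin{theorem}\label{thm:det}
Given a root, the MST can be computed deterministically in $O(D+\sqrt n)$ time with $O(m+n\log^{O(1)}n)$ messages.
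\end{theorem}

\section{A Las Vegas Algorithm with Optimal Time and Message Complexities}

\subsection{Clustering by Random Shifts}

We use the clustering of \cite{MPX13} with a general distribution of shifts. Let $H$ be a connected spanning subgraph of $G$, with distance function $d_H$. Let $1\ge\eta_0\ge\eta_1\ge\cdots>0$ have a divergent sum. Each vertex $u$ independently draws an integer $\delta_u\ge0$ with
\[
\Pr[\delta_u=j\mid\delta_u\ge j]=\eta_j .
\]
The \emph{center} $z(v)$ of $v$ is the vertex $u$ that maximizes $\delta_u-d_H(u,v)$, with ties going to the larger identity. Vertices with the same center form a cluster. An edge is \emph{cut} if its endpoints have different centers.

\begin{lemma}\label{lem:shift}
For every edge $(v,v')$ of $H$ and every vertex $u$,
\[
\Pr[z(v)=u\text{ and }(v,v')\text{ is cut}]\le 2\eta_{d_H(u,v)}\cdot\Pr[z(v)=u].
\]
\end{lemma}

\begin{proof}
Fix all shifts except $\delta_u$. Then $z(v)=u$ exactly when $\delta_u\ge t$, for some threshold $t$. We have $t\ge d_H(u,v)$, because $v$ itself has value $\delta_v\ge0$. Moving from $v$ to $v'$ changes every distance by at most 1, so $\delta_u\ge t+2$ implies $z(v')=u$. Finally,
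$\Pr[\delta_u\le t+1\mid\delta_u\ge t]\le\eta_t+\eta_{t+1}\le2\eta_{d_H(u,v)}$.
\end{proof}

In the algorithms we replace $\delta_u$ by $\min\{\delta_u,R\}$. The bound $R$ will be chosen so that this changes no shift with probability at least $1-n^{-3}$. Each $u$ starts a BFS wave at time $R-\delta_u$. A vertex adopts and forwards only the first wave it sees, counting its own, with ties going to the larger identity. Every vertex on a shortest path from $z(v)$ to $v$ has center $z(v)$. So the waves compute the clusters, together with spanning trees in which $v$ has depth $d_H(z(v),v)\le R$. This takes $O(R)$ rounds and $O(|E(H)|)$ messages.

\subsection{Computing the MST}

\paragraph{Local deletions.}
Let $\rho=\lceil k/\log^2n\rceil$, $\eta_j=1/\rho$ and $R=\lceil4\rho\ln n\rceil=O(k/\log n)$. By Lemma~\ref{lem:shift}, an edge is cut with probability at most $2/\rho+n^{-3}\le3/\rho$.

Start with $H=G$. A \emph{reduction} clusters $H$ and runs the algorithm of Theorem~\ref{thm:basic}, with $g=2$, on the subgraph of $H$ induced by each cluster. It then deletes the inner edges that are not in their cluster's MST. A reduction takes $O(\sqrt n+R\log n)=O(k)$ rounds and $O(|E(H)|+n\log n)$ messages. It preserves the MST of $G$, and leaves only the cut edges and at most $n-1$ others.

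By Markov's inequality, a reduction cuts at most $|E(H)|/\sqrt\rho$ edges, except with probability $3/\sqrt\rho$. Since $\sqrt\rho\ge n^{1/5}$, five such successes leave $O(n)$ edges. We perform a sufficiently large constant number of reductions, after which $|E(H)|=O(n)$ whp.

Next, generate $\Theta(\log n)$ independent clusterings of $H$, one after another, and count their cut edges by a pipelined summation over $\tau$. This takes $O(k)$ rounds and, whp, $O(n\log n)$ messages. Each clustering cuts at most $6|E(H)|/\rho$ edges with probability at least $1/2$. Perform a last reduction with the best of them. Then, whp,
\[
|E(H)|\le n-1+O\big((n/k)\log^2n\big).
\]

\paragraph{Sampling.}
Compute the base forest of $G$ and run one $g$-phase with $g=\lceil\log n\rceil$. Suppose that the MST is not yet complete. Then the base forest had more than $g$ fragments, so $n/k=\Omega(\log n)$. The new forest $\cF$ has $N=O(n/(k\log n))$ fragments. Let $Y$ be the set of edges of $H$ between distinct fragments. All $n-N$ edges of $\cF$ are in $H$, so whp $|Y|=O((n/k)\log^2n)$.

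Sample each edge of $Y$ independently with probability $1/g$. Whp the sample has $O((n/k)\log n)$ edges. By Lemma~\ref{lem:pipe}(a), $\rt$ learns the $\MSF$ $T$ of the sample in $O(k)$ rounds and, whp, $O(n\log n)$ messages.

Call $e\in Y$ \emph{heavy} if its two fragments are joined in $T$ by a path of edges lighter than $e$, and \emph{light} otherwise. No heavy edge is in the MST. Following \cite{KKT95}, we bound the number of light edges by revealing the sample in increasing order of weight. Whether an edge is light is known before its coin is tossed. Every sampled light edge enters $T$, and this happens fewer than $N$ times. So the number of light edges is dominated by the number of tosses of a $1/g$-coin needed to see $N$ heads. Whp this is $O(g(N+\log n))=O((n/k)\log n)$.

\paragraph{Filtering.}
The root computes labels for the nodes of $T$, as in \cite{KKKP04}. In each tree it picks a centroid, and appends to every node's label the centroid's name and the heaviest edge on the path to it. It then removes the centroid and recurses. A label has $O(\log n)$ words. Two nodes are in the same tree if and only if their labels share a centroid, and the last shared centroid lies on the path between them. So the labels of an edge's two fragments determine whether the edge is heavy.

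The labels are delivered to the pieces by Lemma~\ref{lem:pipe}(b), with one key for each word of each label. There are $O(N\log n)=O(k)$ keys and $O((n/r)\log n)$ items. Each piece then broadcasts its label. This takes $O(k)$ rounds and $O(n\log n)$ messages. The endpoints of the edges of $Y$ exchange labels in $O(\log n)$ rounds, using $O(|Y|\log n)$ messages, which is $O(n)$ whp.

Finally, Lemma~\ref{lem:pipe}(a), applied on $\tau$ to the light edges, finds and reports the MST of $G/\cF$. It takes $O(k)$ rounds and, whp, $O(n\log n)$ messages.

The random choices affect neither the output nor the bound on the number of rounds. The number of messages is always $O(mk)=O(n^3)$, so the whp bound also holds in expectation.

\begin{theorem}\label{thm:lv}
Given a root, there is a Las Vegas MST algorithm that always takes $O(D+\sqrt n)$ time, and uses $O(m+n\log n)$ messages in expectation and whp.
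\end{theorem}

\subsection{Electing a Root}\label{sec:elect}

Now there is no root. All vertices start together, knowing a constant $\gamma$ and a number $\hn$ with $n\le\hn\le n^\gamma$. Put
\[
a=40\gamma,\qquad\rho=\lceil\max\{a,\hn^{1/(10\gamma)}\}\rceil,\qquad\eta_j=\frac a{\rho+j},\qquad R=\rho^2 .
\]
Then $R=O(n^{1/5})$, and
\[
\Pr[\delta_u>R]\le\exp\Big(-\sum_{j=0}^{R}\frac a{\rho+j}\Big)\le\rho^{-a}\le n^{-4}.
\]
A \emph{thinning} clusters $H$ with these shifts, and keeps only the cut edges and the edges of the cluster trees. The resulting graph $H'$ is always connected.

\begin{lemma}\label{lem:thin}
With probability $1-O(\rho^{-1/2})$, we have $|E(H')|\le n+|E(H)|/\sqrt\rho$. Whp, $\mathrm{Diam}(H')=O(\mathrm{Diam}(H)+\sqrt n)$.
\end{lemma}

\begin{proof}
An edge is cut with probability $O(1/\rho)$, so Markov's inequality gives the first claim.

Let $v_0,\dots,v_t$ be a shortest path in $H$, and let $\mathrm{dep}(v)$ be the depth of $v$ in its cluster tree. Let $Z_i=1+\mathrm{dep}(v_i)+\mathrm{dep}(v_{i+1})$ if $(v_i,v_{i+1})$ is cut, and $Z_i=0$ otherwise. Replace each maximal part of the path inside a cluster by a walk through the center. This shows that
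\[
d_{H'}(v_0,v_t)\le2R+\sum_iZ_i .
\]
Since $j\eta_j\le a$ for all $j$, Lemma~\ref{lem:shift} shows that each of the two depths contributes at most $2a$ to $\mathbb E[Z_i]$ when shifts are not truncated. Truncation adds at most $(2R+1)n^{-3}$. Hence $\mathbb E[Z_i]=O(1)$.

The variable $Z_i$ lies in $[0,2R+1]$, and depends only on the shifts within distance $R$ of $\{v_i,v_{i+1}\}$. The path is a shortest one, so the variables with indices in one residue class modulo $2R+2$ are independent. By the Chernoff bound, their sum is whp at most twice its mean plus $O(R\log n)$. Thus $\sum_iZ_i=O(t+R^2\log n)=O(t+\sqrt n)$ whp. Take a union bound over all pairs of vertices.
\end{proof}

Starting from $H=G$, perform a sufficiently large constant number of thinnings. This takes $O(n^{1/5})$ rounds and $O(m)$ messages. Each thinning fails the first bound of Lemma~\ref{lem:thin} with probability $n^{-\Omega(1)}$, and $\lceil20\gamma\rceil$ successes leave $O(n)$ edges. So whp the final graph $H$ has $O(n)$ edges and diameter $O(D+\sqrt n)$.

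On $H$ we run the random-rank election of \cite{KPP15}. Every vertex draws a rank from a range of size polynomial in $\hn$, with ties broken by identity, and floods it with echoes. A vertex takes part only in the flood of the least rank it has seen. Only the flood of the overall least rank completes, after $O(\mathrm{Diam}(H))$ rounds, and its origin becomes the root.

After $t$ rounds a vertex holds the least rank within distance $t$. So the number of floods it joins is at most the number of prefix minima among the ranks, listed by distance from it. This is $O(\log n)$ whp, so the election uses $O(n\log n)$ messages whp. It always succeeds within $O(n)$ rounds, so the bounds also hold in expectation. Theorem~\ref{thm:lv} now gives our main result.

\begin{theorem}\label{thm:main}
Suppose that the vertices know a polynomial upper bound on $n$. There is a Las Vegas algorithm that computes the MST, with no designated root, in $O(D+\sqrt n)$ time with $O(m+n\log n)$ messages. Both bounds hold in expectation and whp.
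\end{theorem}

\section{Lower Bounds}

\subsection{Running Time}

The bounds of \cite{PR00,E06,DHK12} force $\Omega(1)$ bits of communication per path of the hard graph. Using the weights, we force $\Omega(\log n)$ bits per path.

Fix $\epsilon>0$, and let $\ell=\lfloor\sqrt n/2\rfloor$, $p=\lceil1/\epsilon\rceil$ and $d=\lceil\ell^{1/p}\rceil$. The vertices are arranged in columns $0,\dots,\ell$. There are $\ell$ \emph{rows}, each a path with one vertex in every column. There are also $p$ \emph{highways}, numbered $0,\dots,p-1$. Highway $i$ is a path with a vertex in every column divisible by $d^i$.

Each vertex of highway $i\ge1$ is joined to the vertex of highway $i-1$ in its column. Each row vertex is joined by a \emph{spoke} to the vertex of highway 0 in its column. To reach $n$ vertices, add leaves to column 0, attached to highway 0. The diameter is $O(pd)$, which is at most $n^\epsilon$ for large $n$.

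Let $x,y\in\{1,\dots,\ell\}^\ell$. In row $i$, give weight $2x_i$ to the spoke in column 0, weight $2y_i+1$ to the spoke in column $\ell$, and weight $2\ell+2$ to the other spokes. All remaining edges have weight 1. The MST contains exactly the lightest spoke of each row. So it contains all the spokes of column 0 if and only if $x\le y$ coordinatewise.

Fix the random bits of an algorithm, and let $T\le\ell/2$. Alice, who knows $x$, and Bob, who knows $y$, can simulate $T$ rounds as follows. After round $t$, Alice knows the states in columns at most $\ell-1-t$, and Bob knows those in columns at least $t+1$. For round $t+1$, Alice lacks only the messages on edges that pass over column $\ell-1-t$. There is at most one such edge per highway. Its sender is in a column at least $\ell-t\ge t+1$, so Bob can supply the message. Alice does the same for Bob. The transcript has $O(T\log n)$ bits, and Alice ends up knowing the states in column 0.

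Suppose that a Las Vegas algorithm has expected time at most $T/2$ on all these inputs. By Markov's inequality and averaging, we can fix its random bits so that it never errs, and halts within $T$ rounds on at least half of the inputs $(x,x)$.

Suppose that two such inputs $(x,x)$ and $(x',x')$ have the same transcript. Then on input $(x,x')$, Alice has the same view as on $(x,x)$. So the vertices of column 0 output all their spokes, which implies $x\le x'$. Symmetrically $x'\le x$, and hence $x=x'$. Therefore $2^{O(T\log n)}\ge\ell^\ell/2$, that is, $T=\Omega(\ell)$.

\begin{theorem}\label{thm:lbtime}
For every fixed $\epsilon>0$, every deterministic or Las Vegas MST algorithm needs $\Omega(\sqrt n)$ expected time on some $n$-vertex graph of diameter at most $n^\epsilon$ with integer weights at most $n$. This holds even if there is a root and all vertices know the topology.
\end{theorem}

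\subsection{Message Complexity}

Fix an integer $C\ge1$. Consider an algorithm without a root, whose vertices are given a large number $\hn$. A ring is \emph{legal} if it has between $\sqrt{\hn}$ and $\hn$ vertices, and has distinct identities and distinct weights from $\{1,\dots,\hn^4\}$. Assume that on every legal ring with $n$ vertices, the algorithm outputs the MST within $Cn$ rounds with probability at least $0.99$.

Orient the rings consistently. Give each vertex an independent \emph{label}, consisting of a uniform identity, a uniform weight for its clockwise edge, and its random bits. An identity or a weight repeats with probability at most $\hn^{-2}$. We run the algorithm in that case too, letting a vertex halt if its behavior is undefined.

\begin{lemma}\label{lem:window}
Let $s$ be an integer with $\sqrt{\hn}\le s\le\hn/8$. On the random ring with $\hn$ vertices, let $\beta$ be the probability that the ring is legal and a given edge carries a message in one of the rounds $s,\dots,8Cs$. Then $\beta\ge1/500$.
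\end{lemma}

\begin{proof}
A \emph{segment} is a set of $s$ consecutive vertices. Its \emph{isolated run} starts from its true states after round $s-1$, and continues through round $8Cs$ with nothing arriving over its two boundary edges. The segment is \emph{closed} if it sends nothing over these edges in the isolated run. Let $X$ be the event that, by the end of this run, one of its vertices has declared its clockwise edge to be outside the MST. Both events depend only on the labels of the segment and of $s$ vertices on each side. So their probabilities are the same on all rings with at least $4s$ vertices.

Suppose that $\beta<1/500$. A segment is closed if its boundary edges are silent in rounds $s,\dots,8Cs$ of the true execution. So it fails to be closed with probability at most $2\beta+\hn^{-2}\le1/200$.

Take a random ring made of $j\in\{4,8\}$ segments. With probability at least $1-8/200-0.01-\hn^{-2}\ge0.94$, the ring is legal, all its segments are closed, and the algorithm succeeds by round $8Cs$. In that case the true execution agrees with the isolated runs. The MST omits exactly one edge, so $X$ holds for exactly one segment.

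For $j=4$ this gives $4\Pr[X]\ge0.94$, so $\Pr[X]\ge0.235$. For $j=8$ it gives $8(\Pr[X]-0.06)\le1$, so $\Pr[X]\le0.185$. This is a contradiction.
\end{proof}

There are $\Omega(\log\hn)$ admissible values of $s$ whose intervals $[s,8Cs]$ are disjoint. Summing Lemma~\ref{lem:window} over these values and over all edges gives the following bound.

\begin{theorem}\label{thm:lbmsg}
Every algorithm as above sends $\Omega(\hn\log\hn)$ messages in expectation on some legal ring with $\hn$ vertices.
\end{theorem}

By Markov's inequality, the theorem applies to every Las Vegas algorithm with expected time $O(D+\sqrt n)$ in the setting of Theorem~\ref{thm:main} with $\gamma=2$.

\begin{thebibliography}{AGPV90}\small

\bibitem[A87]{A87} B. Awerbuch. Optimal distributed algorithms for minimum weight spanning tree, counting, leader election, and related problems. STOC, 1987.

\bibitem[AGLP89]{AGLP89} B. Awerbuch, A. Goldberg, M. Luby and S. Plotkin. Network decomposition and locality in distributed computation. FOCS, 1989.

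\bibitem[AGPV90]{AGPV90} B. Awerbuch, O. Goldreich, D. Peleg and R. Vainish. A trade-off between information and communication in broadcast protocols. J. ACM, 1990.

\bibitem[DHK+12]{DHK12} A. Das Sarma, S. Holzer, L. Kor, A. Korman, D. Nanongkai, G. Pandurangan, D. Peleg and R. Wattenhofer. Distributed verification and hardness of distributed approximation. SIAM J. Comput., 2012.

\bibitem[E06]{E06} M. Elkin. An unconditional lower bound on the time-approximation trade-off for the distributed minimum spanning tree problem. SIAM J. Comput., 2006.

\bibitem[E20]{E20} M. Elkin. A simple deterministic distributed MST algorithm with near-optimal time and message complexities. J. ACM, 2020. arXiv:1703.02411.

\bibitem[EG26]{EG26} M. Elkin and T. Goldenfeld. Time, message and memory-optimal distributed minimum spanning tree and partwise aggregation. arXiv:2603.12156, 2026.

\bibitem[FHO22]{FHO22} O. Fischer, A. Horowitz and R. Oshman. Massively parallel computation in a heterogeneous regime. PODC, 2022.

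\bibitem[FL87]{FL87} G. Frederickson and N. Lynch. Electing a leader in a synchronous ring. J. ACM, 1987.

\bibitem[G85]{G85} E. Gafni. Improvements in the time complexity of two message-optimal election algorithms. PODC, 1985.

\bibitem[GHS83]{GHS83} R. Gallager, P. Humblet and P. Spira. A distributed algorithm for minimum-weight spanning trees. ACM TOPLAS, 1983.

\bibitem[GKP98]{GKP98} J. Garay, S. Kutten and D. Peleg. A sublinear time distributed algorithm for minimum-weight spanning trees. SIAM J. Comput., 1998.

\bibitem[GT23]{GT23} M. Ghaffari and A. Trygub. A near-optimal deterministic distributed synchronizer. PODC, 2023.

\bibitem[HHW18]{HHW18} B. Haeupler, D. E. Hershkowitz and D. Wajc. Round- and message-optimal distributed graph algorithms. PODC, 2018.

\bibitem[IKM26]{IKM26} T. Izumi, N. Kitamura and T. Masuzawa. Beating quadratic time--message trade-off in distributed minimum spanning tree construction. arXiv:2608.30299, 2026.

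\bibitem[KKKP04]{KKKP04} M. Katz, N. Katz, A. Korman and D. Peleg. Labeling schemes for flow and connectivity. SIAM J. Comput., 2004.

\bibitem[KKP13]{KKP13} L. Kor, A. Korman and D. Peleg. Tight bounds for distributed minimum-weight spanning tree verification. Theory Comput. Syst., 2013.

\bibitem[KKT95]{KKT95} D. Karger, P. Klein and R. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. J. ACM, 1995.

\bibitem[KP98]{KP98} S. Kutten and D. Peleg. Fast distributed construction of small $k$-dominating sets and applications. J. Algorithms, 1998.

\bibitem[KPP+15]{KPP15} S. Kutten, G. Pandurangan, D. Peleg, P. Robinson and A. Trehan. On the complexity of universal leader election. J. ACM, 2015.

\bibitem[LPPP05]{LPPP05} Z. Lotker, B. Patt-Shamir, E. Pavlov and D. Peleg. Minimum-weight spanning tree construction in $O(\log\log n)$ communication rounds. SIAM J. Comput., 2005.

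\bibitem[MPX13]{MPX13} G. Miller, R. Peng and S. C. Xu. Parallel graph decompositions using random shifts. SPAA, 2013.

\bibitem[PR00]{PR00} D. Peleg and V. Rubinovich. A near-tight lower bound on the time complexity of distributed minimum-weight spanning tree construction. SIAM J. Comput., 2000.

\bibitem[PRS17]{PRS17} G. Pandurangan, P. Robinson and M. Scquizzato. A time- and message-optimal distributed algorithm for minimum spanning trees. STOC, 2017.

\bibitem[RG20]{RG20} V. Rozho\v{n} and M. Ghaffari. Polylogarithmic-time deterministic network decomposition and distributed derandomization. STOC, 2020.

\bibitem[SWA03]{SWA03} S. Schleimer, D. Wilkerson and A. Aiken. Winnowing: local algorithms for document fingerprinting. SIGMOD, 2003.

\end{thebibliography}
\end{document}
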